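\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}
\newtheorem{coro}{Corollary}
\newtheorem{defn}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\ind}{\mathrm{ind}}

\begin{document}

\title{A Gromov--Lawson--Stolz Theorem for $Q$-Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study which manifolds carry a metric whose scalar curvature and $Q$-curvature are both positive. This condition underlies the positive energy theorem of fourth-order gravity and the theory of constant $Q$-curvature metrics. We prove that, in every dimension $n\geq 5$, it is preserved by surgeries of codimension at least four. We deduce that a closed simply connected $n$-manifold with torsion-free second homology carries such a metric if and only if it is non-spin or has vanishing $\alpha$-invariant. The same criterion decides which of these manifolds compactify an asymptotically Euclidean manifold satisfying the hypotheses of the positive energy theorem. We also show that every finitely presented group occurs as a fundamental group in every dimension $n\geq5$.
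\end{abstract}

\section{Introduction}

The subject of this paper is the topology of manifolds with positive scalar curvature and positive $Q$-curvature. The latter is defined on a Riemannian manifold $(M^n,g)$ by
\begin{align}\label{Q}
Q_g\doteq-\frac{1}{2(n-1)}\Delta_gR_g-\frac{2}{(n-2)^2}|\Ric_g|^2+\frac{n^3-4n^2+16n-16}{8(n-1)^2(n-2)^2}R_g^2 .
\end{align}
Our starting point is the positive energy theorem of Avalos, Laurain and Lira \cite{ALL}. They consider asymptotically Euclidean (AE) manifolds such that
\begin{align}\label{H}
\begin{gathered}
g_{ij}-\delta_{ij}=O_4(|x|^{-\tau})\ \text{ with }\ \tau>\max\{0,\tfrac{n-4}{2}\},\\
Q_g\in L^1,\qquad Q_g\geq0,\qquad Y([g])>0,
\end{gathered}
\end{align}
where $Y$ is the Yamabe invariant. They show that the energy of fourth-order gravity is then non-negative, and that it vanishes only for Euclidean space. They also find that, for $n=3,4$, Euclidean space is the only manifold satisfying (\ref{H}). This leaves open which manifolds satisfy (\ref{H}) when $n\geq5$.

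There is a parallel question for closed manifolds. Let us call a metric \textbf{doubly positive} if $R_g>0$ and $Q_g>0$. For $n\geq5$, such metrics have a Paneitz operator with a maximum principle and a positive mass theorem, and they are conformal to metrics of constant $Q$-curvature \cite{GM,HY}. The compactness theorem of \cite{GKW} holds in the same setting. By \cite{GHL,Li}, a conformal class contains a doubly positive metric exactly when its conformal Laplacian and its Paneitz operator are both positive. The analysis of these conformal classes is thus well developed. Much less is known about the manifolds on which they exist. The standard examples are positive Einstein manifolds, certain products, and locally conformally flat manifolds with small Poincar\'e exponent \cite{QR}. Connected sums of constant $Q$-curvature manifolds were constructed by Lin \cite{Lin}.

For scalar curvature alone, the corresponding question has a classical answer. Gromov--Lawson \cite{GL} and Schoen--Yau \cite{SY} proved that positive scalar curvature survives surgeries of codimension at least three. From this, Gromov--Lawson and Stolz \cite{Stolz1} deduced that a closed simply connected manifold of dimension $n\geq5$ has positive scalar curvature unless it is spin and its invariant $\alpha(M)\in ko_n$ is non-zero. Our main result is the following fourth-order version.

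\begin{theorem}[Classification]\label{Main}
Let $M$ be a closed simply connected manifold of dimension $n\geq5$ such that $H_2(M;\Z)$ is torsion-free. The following are equivalent:
\begin{enumerate}[label=\roman*)]
\item $M$ carries a doubly positive metric;
\item $M$ carries a metric with positive scalar curvature and constant positive $Q$-curvature;
\item $M$ is the compactification of an AE manifold satisfying (\ref{H});
\item $M$ carries a metric with positive scalar curvature;
\item either $M$ is not spin, or $M$ is spin and $\alpha(M)=0$.
\end{enumerate}
\end{theorem}

The theorem covers all $2$-connected manifolds, in particular all homotopy spheres, and all smooth complete intersections of complex dimension at least three. Its geometric ingredient is a surgery theorem.

\begin{theorem}[Surgery]\label{Surgery}
Let $(M^n,g)$ be doubly positive, with $n\geq5$. Let $S\subset M$ be an embedded sphere of codimension $q\geq4$ with trivialised normal bundle, and let $U$ be a neighbourhood of $S$. Then the manifold obtained by surgery on $S$ carries a doubly positive metric which equals $g$ outside $U$.
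\end{theorem}

\begin{coro}\label{Groups}
For every $n\geq5$, every finitely presented group is the fundamental group of a closed doubly positive $n$-manifold, and of an $n$-dimensional AE manifold satisfying (\ref{H}).
\end{coro}

The bound on the dimension in this corollary is optimal. For $n=4$ the group must be finite in the closed case \cite{CGY} and trivial in the AE case \cite{ALL}.

The closest earlier results that we know of concern conditions which are algebraic in the curvature tensor. Hoelzel \cite{Hoelzel} gave a general surgery theorem for such conditions. Botvinnik and Labbi \cite{BL} treated the positivity of $\sigma_1$ and $\sigma_2$ of the Schouten tensor. They obtained surgery in codimension at least five, and a classification for $3$-connected non-string manifolds. Neither result applies to (\ref{Q}), because of the term $\Delta_gR_g$. We control this term by keeping $R_g$ almost superharmonic along the neck. In codimension four the natural profile $r^{-2}$ is exactly harmonic, and the sign of $Q_g$ is decided by the quadratic terms. They turn out to be a positive multiple of $(n-4)^2(3n-4)$. This borderline case is essential for Theorem \ref{Main}, since it removes $\pi_3(M)$ and the string condition from the bordism problem. For the topological part we follow the scheme of \cite{GL,Stolz1}, using the theorems of Stolz and Kreck--Stolz on $\HP^2$-bundles and a construction of Conner and Floyd \cite{CF}.

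Let us also state what we do not prove. The local construction has no counterpart in codimension three, owing to a rigidity phenomenon similar to that of \cite{ALL} (Proposition \ref{Rigid}). For this reason we have not been able to allow arbitrary torsion in $H_2(M;\Z)$; see Remark \ref{Torsion}. We do not know whether some closed manifold of dimension $n\geq5$ has positive scalar curvature but no doubly positive metric. We do show that any such difference disappears after taking the product with a large torus (Proposition \ref{Stable}).

Section 2 contains the model computations, Section 3 proves Theorem \ref{Surgery}, and Section 4 proves Theorem \ref{Main} and its consequences. The results quoted from topology and from $Q$-curvature analysis are stated in Appendices A and B.

\section{Preliminaries}

We begin by fixing notation and computing the curvature of two families of models.

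\bigskip
\noindent\textbf{Notation and conventions:}
\begin{itemize}
\item Manifolds and metrics are smooth, and $\Delta_g=g^{ij}\nabla_i\nabla_j$.
\item $\delta$ is the Euclidean metric and $\sigma$ is the round metric of the unit sphere $S^{q-1}$.
\item On $\R^{n-q}\times\R^q$ we use coordinates $(x,y)$, and we set $r\doteq|y|$ and $k\doteq r^2\sigma=|dy|^2-dr^2$.
\item $\chi:\R\to[0,1]$ is a smooth function equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.
\item A closed manifold is called doubly positive if it carries a doubly positive metric.
\end{itemize}

We will repeatedly use two facts. The signs of $R_g$ and $Q_g$ do not change when $g$ is multiplied by a constant, and their values at a point are smooth functions of the $4$-jet of $g$. Hence a metric is doubly positive at a point if, after rescaling, it is sufficiently $C^4$-close there to a fixed compact family of doubly positive models.

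\begin{defn}[AE manifolds]
An AE manifold is a connected complete manifold $(N,g)$, together with a diffeomorphism between the complement of a compact set and the complement of a ball in $\R^n$, in which $g_{ij}-\delta_{ij}=O_4(|x|^{-\tau})$ for some $\tau>0$. Its \emph{compactification} is $N\cup\{\infty\}$, with $x/|x|^2$ as a chart at $\infty$. Its Yamabe invariant is the infimum, over non-zero $f\in C^\infty_c(N)$, of $E_g(f)/\|f\|^2_{L^{2n/(n-2)}}$, where
\[
E_g(f)\doteq\int_N\Big(\tfrac{4(n-1)}{n-2}|\nabla f|^2+R_gf^2\Big)dV_g .
\]
\end{defn}

\begin{defn}[Einstein bundles]
An Einstein bundle is the total space of a fibre bundle over a closed manifold, whose fibre is a closed Einstein manifold of positive scalar curvature and whose structure group acts by isometries. The base may be a point.
\end{defn}

If the Ricci tensor has exactly one non-zero eigenvalue, of multiplicity $d$, then $|\Ric_g|^2=R_g^2/d$ and (\ref{Q}) becomes
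\begin{align}\label{gamma}
Q_g=-\frac{\Delta_gR_g}{2(n-1)}+\gamma_{n,d}R_g^2,\qquad
\gamma_{n,d}\doteq\frac{d(n^3-4n^2+16n-16)-16(n-1)^2}{8d(n-1)^2(n-2)^2}.
\end{align}
The constant $\gamma_{n,d}$ increases with $d$, and
\begin{align*}
\gamma_{n,3}=\frac{(n-4)^2(3n-4)}{24(n-1)^2(n-2)^2},\qquad
\gamma_{n,2}=\frac{n(n-4)(n-8)-24}{8(n-1)^2(n-2)^2}.
\end{align*}
Therefore $\gamma_{n,d}>0$ if $d\geq3$ and $n\geq5$, and also if $d=2$ and $n\geq9$.

\begin{prop}\label{Bundles}
An $n$-dimensional Einstein bundle with $d$-dimensional fibre is doubly positive if $d\geq3$ and $n\geq5$, or if $d=2$ and $n\geq9$.
\end{prop}
\begin{proof}
Let $(F,h)$ be the fibre. Choose a connection and a metric $g_0$ on the base, and consider the submersion metric $\lambda^2g_0+h$. In local trivialisations over rescaled normal coordinates, it converges smoothly to $\R^{n-d}\times F$ as $\lambda\to\infty$, uniformly in the base point. By (\ref{gamma}), this product has $R=R_h>0$ and $Q=\gamma_{n,d}R_h^2>0$.
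\end{proof}

\begin{prop}\label{Cones}
Let $n\geq5$ and $4\leq q\leq n$. On $\R^{n-q}\times(\R^q\backslash\{0\})$ the following holds.
\begin{enumerate}[label=\roman*)]
\item For each $0<a<1$, the cone metric $|dx|^2+dr^2+a^2r^2\sigma$ is doubly positive.
\item The derivatives at $t=0$ of the scalar curvature and of the $Q$-curvature of $\delta-t\,r^{1/2}k$ are both positive.
\end{enumerate}
\end{prop}
\begin{proof}
The metric $|dx|^2+dr^2+f(r)^2\sigma$ has scalar curvature
\begin{align}\label{warped}
R=-2(q-1)\frac{f''}{f}+(q-1)(q-2)\frac{1-f'^2}{f^2}.
\end{align}
For $f=ar$ this gives $R=(q-1)(q-2)(a^{-2}-1)r^{-2}>0$, and the Ricci tensor is a multiple of $\sigma$. Moreover $\Delta r^{\beta}=\beta(\beta+q-2)r^{\beta-2}$ for every $a$. Thus (\ref{gamma}) yields
\[
Q=\frac{q-4}{n-1}\,\frac{R}{r^2}+\gamma_{n,q-1}R^2>0 .
\]
For ii), insert $f=r-\frac t2r^{3/2}+O(t^2)$ in (\ref{warped}). The quadratic terms of (\ref{Q}) do not contribute at first order, so
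\[
\dot R=\tfrac32(q-1)\big(q-\tfrac32\big)r^{-3/2}>0,\qquad
\dot Q=-\frac{\Delta\dot R}{2(n-1)}=\frac{3\big(q-\frac72\big)}{4(n-1)}\,\frac{\dot R}{r^2}>0 .\qedhere
\]
\end{proof}

\section{The surgery theorem}

We will first give the metric a slight conical singularity along $S$. Then we narrow the cone slowly, until it can be joined to a cylinder. The first step is the delicate one. When $q=4$, a cone with deficit $\eta$ has $Q$-curvature of order $\eta^2r^{-4}$, whereas the geometry of $M$ produces errors of order $\eta r^{-3}$. Part ii) of Proposition \ref{Cones} provides a correction which dominates these errors.

\begin{proof}[Proof of Theorem \ref{Surgery}]
Put $p=n-q$. After making the normal frame orthonormal, we use the normal exponential map to identify a tube around $S$, contained in $U$, with a neighbourhood of $S\times\{0\}$ in $S\times\R^q$. Let $g_S$ be the metric induced on $S$. The smooth tensor $g-g_S-|dy|^2$ vanishes along $S$.

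Near a point $z=(x,y)$ with $|y|=\rho>0$, take $g_S$-normal coordinates centred at $x$, divide all coordinates by $\rho$, and multiply the metric by $\rho^{-2}$. We call the result the \emph{rescaled metric at $z$}. We consider it on the fixed domain $\{|x|<1,\ \frac12<|y|<2\}$, in which $z$ is a point with $x=0$ and $|y|=1$. The rescaling of $g$ at $z$ has the form
\begin{align}\label{error}
\delta+e,\qquad \|e\|_{C^4}\leq C\rho .
\end{align}

\medskip
\noindent\textbf{Creating a cone}

For small $r_0,\eta>0$, define on $M\backslash S$
\[
g_1\doteq g-\eta\,\chi(r/r_0)\,(1+r^{1/2})\,k .
\]
At a point $z$ with $\rho<r_0$, the rescaling of $g_1$ has the same $4$-jet as
\[
\delta+e+h,\qquad h\doteq-\eta k-\eta\rho^{1/2}r^{1/2}k .
\]
Let $\mathcal F$ denote either the scalar curvature or the $Q$-curvature at $z$, as a smooth function of this jet. In the next two formulas the error terms are uniform in $z$ and $\eta$. Since $\mathcal F(\delta)=0$ and $\|h\|_{C^4}\leq C\eta$, the mixed second difference of $\mathcal F$ and (\ref{error}) give
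\[
\mathcal F(\delta+e+h)=\mathcal F(\delta+e)+\mathcal F(\delta+h)+O(\eta\rho).
\]
Expanding around $\delta-\eta k$, we also have
\[
\mathcal F(\delta+h)=\mathcal F(\delta-\eta k)+\eta\rho^{1/2}\big(c+O(\eta)\big),
\]
where $c>0$ is the derivative computed in Proposition \ref{Cones} ii). Now $\mathcal F(\delta+e)>0$, because $g$ is doubly positive. Also $\mathcal F(\delta-\eta k)>0$, because $\delta-\eta k$ is the cone metric with $a=a_0\doteq\sqrt{1-\eta}$. Consequently
\[
\mathcal F(\delta+e+h)>\eta\rho^{1/2}\big(c-C\eta-C\rho^{1/2}\big).
\]
We fix $r_0$ so that $Cr_0^{1/2}<c/2$. Then $g_1$ is doubly positive on $\{0<r<r_0\}$ for all small $\eta$. On the compact set $\{r_0\leq r\leq2r_0\}$ it converges smoothly to $g$ as $\eta\to0$. We can therefore fix $\eta$ so that $g_1$ is doubly positive on all of $M\backslash S$.

\medskip
\noindent\textbf{Making the cone exact}

On $\{r<r_0\}$, write $g_1=g_S+dr^2+a_0^2r^2\sigma+e_1$. The rescaling of $e_1$ at $z$ has $C^4$-norm $O(\rho^{1/2})$. For $r_1<r_0/2$, replace $e_1$ by $(1-\chi(r/r_1))e_1$, and call the new metric $g_2$. At all points with $\rho\leq2r_1$, the rescaling of $g_2$ is within $O(r_1^{1/2})$ of the fixed cone metric with $a=a_0$. By Proposition \ref{Cones} i), $g_2$ is doubly positive when $r_1$ is small. It equals $g_S+dr^2+a_0^2r^2\sigma$ for $r\leq r_1$.

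\medskip
\noindent\textbf{Narrowing the cone}

Fix a smooth function $\psi>0$ with $\psi(s)=1$ for $s\leq1$ and $\psi(s)=s$ for $s\geq2$. Consider the metric
\begin{align}\label{neck}
|dx|^2+ds^2+a_1^2\psi(s)^2\sigma\quad\text{on}\quad\R^p\times[\tfrac14,3]\times S^{q-1}.
\end{align}
Multiply it by $(a_1\psi(s_0))^{-2}$ and centre it at $s=s_0$. As $a_1\to0$, the result converges smoothly to $\R^{p+1}\times S^{q-1}$, uniformly in $s_0$. This limit is doubly positive, since $\gamma_{n,q-1}>0$. So we can fix $a_1\in(0,a_0)$ for which (\ref{neck}) is doubly positive.

Next, for small $\epsilon>0$ and $r_2<r_1$, replace $g_2$ on $\{r\leq r_2\}$ by
\[
g_3\doteq g_S+dr^2+a(r)^2r^2\sigma,\qquad a(r)\doteq a_1+(a_0-a_1)\,\chi\big(\epsilon\log(r_2/r)\big).
\]
Its rescaling at $z$ is within $O(\epsilon+r_2)$ of the cone metric with $a=a(\rho)$. The cones with $a\in[a_1,a_0]$ form a compact family of doubly positive models. Hence $g_3$ is doubly positive for small $\epsilon$ and $r_2$. For some $r_3>0$ we have $a(r)=a_1$ whenever $r\leq r_3$.

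\medskip
\noindent\textbf{Attaching the handle}

For $\lambda<r_3/3$, replace $g_3$ on $\{\lambda/2\leq r\leq3\lambda\}$ by
\[
g_S+dr^2+a_1^2\lambda^2\psi(r/\lambda)^2\sigma,
\]
and discard the region $\{r<\lambda/2\}$. After multiplication by $\lambda^{-2}$ this metric converges to (\ref{neck}) as $\lambda\to0$, so it is doubly positive for small $\lambda$. Near the boundary it is the product $g_S+dr^2+(a_1\lambda)^2\sigma$.

Finally, choose a metric $g_D$ on the disc $D^{p+1}$, independent of $\lambda$, which is a product near the boundary and induces $g_S$ there. As in Proposition \ref{Bundles}, the metric $g_D+(a_1\lambda)^2\sigma$ on $D^{p+1}\times S^{q-1}$ is doubly positive for small $\lambda$. The two pieces glue to a smooth metric on the surgered manifold.
\end{proof}

The case $q=n$ shows that connected sums of doubly positive manifolds are doubly positive.

\subsection*{Rigidity in lower codimension}

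The Gromov--Lawson construction in codimension three rests on the fact that an asymptotically flat end can be joined to a cylindrical neck while keeping $R\geq0$. The next proposition shows that this becomes impossible when we also require $Q\geq0$, however slowly the metric approaches the flat one.

\begin{prop}\label{Rigid}
Let $(N^n,g)$ be connected, with $n\geq3$, $R_g\geq0$ and $Q_g\geq0$. Suppose that $N$ has an end $T^{n-q}\times\{y\in\R^q:|y|\geq1\}$, with $1\leq q\leq3$, on which $r^j|\partial^j(g-\delta)|\to0$ as $r\to\infty$ for $j=0,1,2$. Then $g$ is Ricci-flat.
\end{prop}
\begin{proof}
By (\ref{Q}), we have $(\Delta_g-cR_g)R_g\leq0$ for some $c=c(n)>0$. By the strong maximum principle, either $R_g\equiv0$ or $R_g>0$. In the first case, (\ref{Q}) and $Q_g\geq0$ force $\Ric_g\equiv0$. In the second case, since $R_g=o(r^{-2})$, we have
\[
(\Delta_g-cR_g)r^{-2}=\big(2(4-q)+o(1)\big)r^{-4}>0
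\]
for $r\geq r_0$, with $r_0$ large. Choose $\epsilon>0$ so that $R_g\geq\epsilon r^{-2}$ on $\{r=r_0\}$. The maximum principle extends this inequality to $\{r\geq r_0\}$, which contradicts $R_g=o(r^{-2})$.
\end{proof}

\section{The classification theorem}

We first turn Theorem \ref{Surgery} into a statement about bordism, valid for any fundamental group. Let $B$ be a connected CW complex with finite skeleta, equipped with a stable vector bundle. A $B$-manifold is a manifold with a map to $B$ and an identification of its stable tangent bundle with the pull-back of this bundle. We call a bordism class \textbf{positive} if it has a doubly positive representative, possibly disconnected. In each dimension $n\geq5$ the positive classes form a subgroup.

\begin{prop}\label{Bordism}
Let $M$ be a closed connected $B$-manifold of dimension $n\geq7$ whose map to $B$ is $3$-connected. If its bordism class is positive, then $M$ is doubly positive.
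\end{prop}
\begin{proof}
Let $W^{n+1}$ be a $B$-bordism between $M$ and a doubly positive manifold $X$. Since $n+1\geq8$, Theorem \ref{Handles} i) allows us to assume that $W\to B$ is $4$-connected. Then the pair $(W,M)$ is $3$-connected. By Theorem \ref{Handles} ii), $W$ is built from $M\times[0,1]$ with handles of index $q\geq4$. Seen from $X$, such a handle is a surgery of codimension $q$, or the birth of a sphere if $q=n+1$. Theorem \ref{Surgery} now gives the result.
\end{proof}

It remains to find doubly positive generators for the relevant bordism groups. Write $K_s\doteq(\CP^\infty)^s$, and let $\Omega_m(Z)$ be the spin bordism group of a space $Z$. Let $\Omega^c_m(Z)$ be its spin$^c$ bordism group. Its elements are represented by closed manifolds $N\to Z$ with a complex line bundle $L$ and a spin structure on $TN\oplus L$. We omit $Z$ when it is a point. We will use the homomorphisms
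\[
D:\Omega_{m+2}(\CP^\infty\times Z)\to\Omega^c_m(Z),\qquad
\Theta:\Omega^c_m\to\Omega^c_{m-4},\qquad
\ind:\Omega^c_{2j}\to\Z .
\]
Here $D$ takes the zero set of a generic section of the line bundle classified by the first factor, $\Theta$ takes the zero set of a generic section of $L\oplus L$, and $\ind$ is the index of the spin$^c$ Dirac operator.

Let $T_m(Z)\subset\Omega_m(Z)$ be the subgroup represented by $\HP^2$-bundles, as in Theorem \ref{StolzThm}, and set $T^c_m\doteq D(T_{m+2}(\CP^2))$. The classes in $T^c_m$ are represented by $\HP^2$-bundles with $L$ pulled back from the base. In particular, $T^c_m=0$ for $m<8$.

Given a spin$^c$ manifold $(N,L)$, let
\[
\Psi(N)\doteq\mathbb P(L^{-1}\oplus\C^2)\longrightarrow N
\]
be the bundle of lines, and let $H$ be the dual of its tautological line bundle. This is an Einstein bundle with fibre $\CP^2$. The construction is taken from \cite{CF}, where it is used in complex bordism. Bundles with fibre $\CP^2$ also appear in the study of spin$^c$ scalar curvature problems \cite{BR}.

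\begin{prop}\label{Spinc}
The manifold $\Psi(N)$ has a spin$^c$ structure with $\Theta[\Psi(N)]=[N]$ and, in even dimensions, $\ind\,\Psi(N)=0$. The maps
\[
(\ind,\Theta):\Omega^c_m/T^c_m\to\Z\oplus\Omega^c_{m-4}\quad(m\text{ even}),\qquad
\Theta:\Omega^c_m/T^c_m\to\Omega^c_{m-4}\quad(m\text{ odd})
\]
are isomorphisms for $m\geq0$. Hence $\Omega^c_m$ is generated by $T^c_m$, by the manifolds $\Psi(N)$ with $N$ in any generating set of $\Omega^c_{m-4}$, and, if $m$ is even, by $\CP^{m/2}$.
\end{prop}
\begin{proof}
The vertical tangent bundle of $\Psi(N)$ has first Chern class $3c_1(H)-c_1(L)$. Since $w_2(N)\equiv c_1(L)$ modulo $2$, the bundle $T\Psi(N)\oplus H$ is spin. The two coordinates of $\C^2$ are sections of $H$. They vanish transversally along $\mathbb P(L^{-1})=N$, where $H=L$. Restriction to this copy of $N$ is an isomorphism on $H^1(\,\cdot\,;\Z/2)$, so the spin structure can be chosen to induce the given one on $N$. Thus $\Theta[\Psi(N)]=[N]$. On each fibre, the Dirac operator is the Dolbeault operator of $\mathcal O(-1)\to\CP^2$, which is invertible. The index of $\Psi(N)$ therefore vanishes.

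By Theorem \ref{PT} i), the group $\ker\Theta/T^c_m$ is a quotient of the finitely generated group
\[
A_m\doteq\Omega_{m+2}(\CP^2)\big/\big(T_{m+2}(\CP^2)+\Omega_{m+2}\big).
\]
Localised at $2$, this group is $\widetilde{ko}_{m+2}(\CP^2)\cong ku_m$, by Theorems \ref{StolzThm} ii) and \ref{PT} iii). After inverting $2$, the space $\CP^2$ is stably equivalent to $S^2\vee S^4$. So $A_m[\frac12]$ is a quotient of $(ko_m\oplus ko_{m-2})[\frac12]$, by Theorem \ref{StolzThm} i). In both cases we find a cyclic module for even $m$ and zero for odd $m$. Hence $\ker\Theta/T^c_m$ is cyclic for even $m$ and zero for odd $m$. This settles the odd case.

Let $m$ be even. The index vanishes on $T^c_m$, by the Lichnerowicz formula applied after shrinking the fibres. With the spin$^c$ structure given by its complex structure, $\CP^{m/2}$ has index $1$. If $N$ represents $\Theta[\CP^{m/2}]$, then $[\CP^{m/2}]-[\Psi(N)]$ lies in $\ker\Theta$ and has index $1$. So $\ind$ maps the cyclic group $\ker\Theta/T^c_m$ onto $\Z$, and it must be an isomorphism.
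\end{proof}

For a multi-index $I=(i_1,\dots,i_s)$, write $\CP^I\doteq\CP^{i_1}\times\dots\times\CP^{i_s}\subset K_s$ and $|I|\doteq\sum i_l$.

\begin{prop}\label{Generators}
Let $n\geq6$ and $s\geq0$. Every class in $\Omega^c_n(K_s)$ is positive, and so is every class in $\Omega_n(K_s)$ with vanishing $\alpha$-invariant. If $n=6$, the doubly positive representative can be chosen with simply connected components and no homology in odd degrees.
\end{prop}
\begin{proof}
We will use that a product of Einstein manifolds of positive scalar curvature is Einstein once its factors are suitably scaled.

\medskip
\noindent\textbf{The spin$^c$ case}

By Theorem \ref{PT} ii), $\Omega^c_n(K_s)$ is generated by products $N\times\CP^I$, where $N$ is one of the generators from Proposition \ref{Spinc}. If $|I|\geq2$, such a product is an Einstein bundle with fibre $\CP^I$. If $|I|\leq1$, then $\dim N\geq4$, and the product is an Einstein bundle with fibre $\HP^2$ or $\CP^j$, $j\geq2$. Proposition \ref{Bundles} applies in both cases. For $n=6$ we only need $N=\CP^j$, with $0\leq j\leq3$, and $N=\Psi(\CP^1)$. This gives the last assertion.

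\medskip
\noindent\textbf{The spin case}

We claim that, for every $s\geq0$,
\begin{align}\label{claim}
D\text{ maps the positive classes of }\Omega_n(\CP^\infty\times K_s)\text{ onto }\Omega^c_{n-2}(K_s).
\end{align}
Assume this for the moment. The kernel of $D$ is $\Omega_n(K_s)$. By induction on $s$, every class in $\Omega_n(K_s)$ is then the sum of a positive class and a class in $\Omega_n$. Positive classes have $\alpha=0$ by \cite{Hitchin}. So if the original class has $\alpha=0$, then so does the second summand. By Theorem \ref{StolzThm} i) this summand lies in $T_n$. It is therefore positive, and it vanishes if $n<8$. It remains to prove (\ref{claim}).

\medskip
\noindent\underline{I) $n\geq9$}

\medskip
Given $(N,L)$ with a map to $K_s$, let $X=\mathbb P(L^{-1}\oplus\C)\to N$, with $H$ defined as before. The vertical tangent bundle has first Chern class $2c_1(H)-c_1(L)$, so $X$ is spin. The coordinate of $\C$ is a section of $H$ which vanishes transversally along $\mathbb P(L^{-1})=N$. As in Proposition \ref{Spinc}, we can choose the spin structure so that $D[X,H]=[N,L]$. Since $X$ is an Einstein bundle with fibre $S^2$, it is doubly positive by Proposition \ref{Bundles}.

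\medskip
\noindent\underline{II) $n=7$}

\medskip
Proposition \ref{Spinc} gives $\Omega^c_1=\Omega^c_3=\Omega^c_5=0$. Hence $\Omega^c_5(K_s)=0$.

\medskip
\noindent\underline{III) $n=6,8$}

\medskip
Consider the following spin manifolds $F$ with line bundles $L$, where $\mathcal Q\subset\CP^5$ is the quadric, and let $N$ be a smooth divisor of $L$.
\[
\begin{array}{c|c|c|c|c}
\dim N & F & L & \ind\,N & \Theta[N]\\ \hline
0 & \CP^1 & \mathcal O(1) & 1 & \\
2 & \CP^1\times\CP^1 & \mathcal O(1,1) & 1 & \\
4 & \CP^3 & \mathcal O(2) & 1 & \\
4 & \CP^3 & \mathcal O(1) & 0 & \text{a point}\\
6 & \mathcal Q & \mathcal O(2) & 1 & \\
6 & \mathcal Q & \mathcal O(1) & 0 & (\CP^1,\mathcal O(2))
\end{array}
\]
In the rows with index $1$, the divisor $N$ is a point or a Fano manifold with anticanonical bundle $L|_N$, and the index is its Todd genus. We do not need $\Theta[N]$ in those rows. In the other two rows, the index is the holomorphic Euler characteristic of $\mathcal O(-1)$ on $\CP^2$ or on the quadric threefold, and $\Theta[N]$ generates $\Omega^c_0$ or $\Omega^c_2$. By Proposition \ref{Spinc}, these divisors generate $\Omega^c_m$ for all $m\leq6$.

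Take a row of the table and a multi-index with $\dim N+2|I|=n-2$. We construct a spin Einstein manifold $X$ of positive scalar curvature which fibres over $\CP^I$ with fibre $F$, together with a line bundle restricting to $L$ on the fibres. If $\CP^I$ is spin, take $X=F\times\CP^I$. Otherwise $\CP^I$ has exactly one factor $\CP^2$, because $|I|\leq3$. Then $\dim N\leq2$, so $F$ has a factor $\CP^1$. In $F\times\CP^I$, replace the product of these two factors by the flag manifold $\mathbb P(T\CP^2)\to\CP^2$. This manifold is spin and K\"ahler--Einstein, and it has a line bundle of degree one on the fibres.

The class $D[X]$ is represented by a manifold mapping to $\CP^I$ with regular fibre $N$. Collapsing $\CP^I$ onto its top cell, we see that
\[
D[X]=[N][\CP^I]+\sum_{|J|<|I|}b_J[\CP^J],\qquad b_J\in\Omega^c_* .
\]
Induction on $|I|$ and Theorem \ref{PT} ii) now prove (\ref{claim}). All the manifolds $X$ used here are simply connected and have no homology in odd degrees.
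\end{proof}

We can now prove the implication v) $\Rightarrow$ i) of Theorem \ref{Main} for $n\geq7$. Since $H_2(M;\Z)$ is free, we can choose a basis $x_1,\dots,x_s$ of $H^2(M;\Z)$ such that $w_2(M)$ is either zero or the reduction of $x_1$. This basis defines a map $M\to K_s$ which is an isomorphism on $\pi_2$. Let $L_1$ be the line bundle with Chern class $x_1$. Choose a spin structure on $TM$ in the first case, and on $TM\oplus L_1$ in the second. This makes $M$ a $B$-manifold, with
\[
B=B\mathrm{Spin}\times K_s .
\]
The corresponding bordism group is $\Omega_n(K_s)$ in the first case and $\Omega^c_n(K_{s-1})$ in the second. The map $M\to B$ is $3$-connected, since $B\mathrm{Spin}$ is $3$-connected and $\pi_3(K_s)=0$. Under assumption v), the class of $M$ is positive by Proposition \ref{Generators}. So $M$ is doubly positive by Proposition \ref{Bordism}.

\subsection{The 5- and 6-dimensional cases}

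If $n=5$, then by Theorem \ref{Low} i) the manifold $M$ is $S^5$ or a connected sum of linear $S^3$-bundles over $S^2$. It is doubly positive by Proposition \ref{Bundles} and Theorem \ref{Surgery}.

Let $n=6$, and give $M$ the $B$-structure described above. Take the representative of its class provided by Proposition \ref{Generators}. For each element of a basis of $\pi_2(K_s)$, add a linear $S^4$-bundle over $S^2$ which maps to $K_s$ through this element. We choose the trivial or the non-trivial bundle, as required by $w_2$, so that the associated disc bundle is a $B$-manifold. The bordism class is then unchanged. Let $X$ be the connected sum of all the components. It is doubly positive, simply connected and $B$-bordant to $M$. It has no homology in odd degrees, and $H_2(X)\to H_2(K_s)$ is onto.

The kernel of this last map is a direct summand on which $w_2$ vanishes. So a basis of the kernel is represented by disjoint $2$-spheres with trivial normal bundles. They have codimension four, and surgery on them gives a doubly positive, simply connected manifold $X'$. The $B$-structure extends over the trace of these surgeries, and $H_2(X')\cong H_2(K_s)$. Each surgery lowers $b_2$ by one and the Euler characteristic by two, so $b_3(X')=0$.

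The maps to $K_s$ identify $H^2(X')$ with $H^2(M)$. This identification preserves $w_2$. It also preserves the cubic form and the pairing with $p_1$, since these are given by bordism invariants. By Theorem \ref{Low} ii), $M$ is diffeomorphic to the connected sum of $X'$ with $b_3(M)/2$ copies of $S^3\times S^3$. Hence $M$ is doubly positive, and v) $\Rightarrow$ i) holds for all $n\geq5$.

\subsection{Asymptotically Euclidean manifolds}

We now return to the hypotheses of the positive energy theorem. The first half of the next proposition uses the stereographic projection of \cite{ALL}.

\begin{prop}\label{AE}
Let $M$ be a closed connected manifold of dimension $n\geq5$. If $M$ is doubly positive, then it is the compactification of an AE manifold satisfying (\ref{H}). Conversely, any such compactification carries a metric of positive scalar curvature.
\end{prop}
\begin{proof}
Apply Theorem \ref{Surgery} to the connected sum of $M$ with a round sphere. This gives a doubly positive metric on $M$ which is round near some point $p$. Let $g$ be a conformal metric which is flat near $p$. By Theorem \ref{GMthm} and conformal covariance, $P_g$ has a positive Green function $G$ with pole at $p$. In flat coordinates, $G$ is a positive multiple of $|x|^{4-n}$ plus a smooth function. After an inversion, $\hat g=G^{\frac4{n-4}}g$ is therefore an AE metric of order $\tau=n-4$ on $M\backslash\{p\}$. It satisfies $Q_{\hat g}=0$ and $Y([\hat g])\geq Y([g])>0$, so (\ref{H}) holds.

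Conversely, let $(N,g)$ satisfy (\ref{H}). Since $R_g\in L^{n/2}$ and $Y([g])>0$, H\"older's inequality gives
\[
\|\nabla f\|_{L^2}^2+\|f\|^2_{L^{2n/(n-2)}}\leq CE_g(f)\qquad\text{for all }f\in C_c^\infty(N).
\]
On the end, put $g_\rho=\delta+\chi(|x|/\rho)(g-\delta)$. As $\rho\to\infty$, we have $g_\rho\to g$ uniformly and $R_{g_\rho}\to R_g$ in $L^{n/2}$. Hence $|E_{g_\rho}(f)-E_g(f)|\leq o(1)E_g(f)$, and $Y([g_\rho])>0$ for large $\rho$. The metric $g_\rho$ is Euclidean near infinity, so its conformal class extends smoothly to the compactification. A point has zero capacity, so the extended class has positive Yamabe invariant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
We have shown v) $\Rightarrow$ i). Theorem \ref{GMthm} gives i) $\Rightarrow$ ii), and Proposition \ref{AE} gives ii) $\Rightarrow$ iii) $\Rightarrow$ iv). Finally, iv) $\Rightarrow$ v) is the theorem of Lichnerowicz and Hitchin \cite{Hitchin}.
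\end{proof}

\begin{proof}[Proof of Corollary \ref{Groups}]
Take a connected sum of copies of $S^1\times S^{n-1}$, one for each generator. Perform surgery on disjoint circles representing the relations. These circles have trivial normal bundles and codimension $n-1\geq4$, so the result is doubly positive. Proposition \ref{AE} gives the AE manifold, and removing a point does not change the fundamental group.
\end{proof}

\subsection{Other fundamental groups and torsion}

Proposition \ref{Bordism} also gives classification results for some infinite groups. The next one includes free groups and free abelian groups.

\begin{coro}
Let $M$ be a closed connected spin manifold of dimension $n\geq7$. Suppose that $\pi_2(M)=0$ and that $\pi=\pi_1(M)$ is a right-angled Artin group. Then $M$ is doubly positive if and only if it carries a metric of positive scalar curvature.
\end{coro}
\begin{proof}
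The space $B\pi$ is a union of coordinate subtori $\mathbb T^I$ of a torus $\mathbb T$, and it splits stably as a wedge of spheres. So $[M]=\sum_I[N_I\times\mathbb T^I]$ in $\Omega_n(B\pi)$, for certain spin manifolds $N_I$. If $M$ has positive scalar curvature, its image $\sum_I\alpha(N_I)[\mathbb T^I]$ in $KO_n(\mathbb T)$ vanishes \cite{Rosenberg}. The classes $[\mathbb T^I]$ are part of a basis of $KO_*(\mathbb T)$, so each $\alpha(N_I)$ is zero. By Theorem \ref{StolzThm} i), $[M]$ is represented by $\HP^2$-bundles. Now apply Propositions \ref{Bundles} and \ref{Bordism}, with $B=B\mathrm{Spin}\times B\pi$.
\end{proof}

\begin{remark}\label{Torsion}
Let $M$ be simply connected, with $n\geq7$, and suppose that $A=H_2(M;\Z)$ has torsion. Then $K_s$ has to be replaced by $K(A,2)$. A surjection $\Z^s\to A$ induces a map between the corresponding bordism groups which is rationally onto, and so has finite cokernel. By Propositions \ref{Bordism} and \ref{Generators}, Theorem \ref{Main} remains true for $M$ whenever its class vanishes in this finite group. We have not found doubly positive representatives for the other classes.
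\end{remark}

We close by showing that, with no assumption on the topology, the two curvature conditions agree stably.

\begin{prop}\label{Stable}
If $M$ is a closed connected manifold with positive scalar curvature, then $M\times T^l$ is doubly positive for all sufficiently large $l$.
\end{prop}
\begin{proof}
Let $R_g>0$, and let $u>0$ be the first eigenfunction of $\mathcal L=-\Delta_g+\frac14R_g$, with eigenvalue $\mu>0$. Let $\bar g$ be the product of $g$ with a flat metric, and put $n=\dim M+l$. By (\ref{Q}) and (\ref{Paneitz}), as $l\to\infty$ we have, uniformly on $M$,
\[
P_{\bar g}u\longrightarrow\Delta_g^2u-\tfrac12\mathrm{div}_g(R_g\nabla u)+\big(\tfrac1{16}R_g^2-\tfrac14\Delta_gR_g\big)u=\mathcal L^2u=\mu^2u>0 .
\]
Similarly,
\[
\big(-\Delta_g+\tfrac{n-2}{4(n-1)}R_g\big)u^{\frac{n-2}{n-4}}\longrightarrow\mu u>0 .
\]
The two left-hand sides have the signs of the $Q$-curvature and of the scalar curvature of $u^{\frac4{n-4}}\bar g$, respectively.
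\end{proof}

\appendix
\numberwithin{equation}{section}

\section{Appendix: Some topological results}

Here we state the results from differential topology which were used above. The first is surgery below the middle dimension \cite{Kreck}, together with Wall's theorem on handle decompositions \cite{Wall2}.

\begin{thm}\label{Handles}
Let $W$ be a compact $m$-dimensional $B$-bordism, with $B$ as in Section 4.
\begin{enumerate}[label=\roman*)]
\item By surgeries in its interior, $W$ can be changed into a $B$-bordism whose map to $B$ is $\lfloor m/2\rfloor$-connected.
\item If $W$ is connected, $M$ is one of its two ends, and $(W,M)$ is $j$-connected with $j\leq m-4$, then $W$ has a handle decomposition relative to $M$ with no handles of index at most $j$.
\end{enumerate}
\end{thm}

Let $ko$ and $ku$ denote connective real and complex $K$-theory. For $m\geq0$, the group $ku_m$ is $\Z$ if $m$ is even and zero otherwise. The group $ko_m$ is $\Z$ if $m\equiv0\pmod4$, it is $\Z/2$ if $m\equiv1,2\pmod8$, and it is zero otherwise.

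\begin{thm}\label{PT}
With the notation of Section 4, the following holds.
\begin{enumerate}[label=\roman*)]
\item The map $D$ is onto, with kernel $\Omega_{m+2}(Z)$. The kernel of $\Theta:\Omega^c_m\to\Omega^c_{m-4}$ is $D(\Omega_{m+2}(\CP^2))$.
\item $\Omega^c_*(K_s)$ is a free $\Omega^c_*$-module with basis $\{[\CP^I]\}$.
\item $\widetilde{ko}_{m+2}(\CP^2)\cong ku_m$.
\end{enumerate}
\end{thm}

Part i) follows from the Pontryagin--Thom construction, because $\CP^\infty/\CP^{j-1}$ is the Thom space of $j$ copies of the universal line bundle. For $j=1$, this identifies $\Omega_{m+2}(\CP^\infty\times Z,Z)$ with $\Omega_m^c(Z)$ through $D$. For $j=3$, it identifies $\Omega_{m+2}(\CP^\infty,\CP^2)$ with $\Omega^c_{m-4}$ through $\Theta\circ D$, since $L\oplus L$ is canonically spin. Part ii) holds in any complex oriented homology theory \cite{Adams}. Part iii) is Wood's theorem; see \cite{BG}.

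\begin{thm}[Stolz \cite{Stolz1,Stolz2}, Kreck--Stolz \cite{KS}]\label{StolzThm}
Let $T_m(Z)\subset\Omega_m(Z)$ consist of the classes of $\HP^2$-bundles over closed spin manifolds, with structure group the isometry group $PSp(3)$, and with a map to $Z$ which factors through the base. Then:
\begin{enumerate}[label=\roman*)]
\item $\alpha$ induces an isomorphism $\Omega_m/T_m\cong ko_m$;
\item the natural map $\Omega_m(Z)/T_m(Z)\to ko_m(Z)$ is an isomorphism after localising at $2$.
\end{enumerate}
\end{thm}

\begin{thm}[Barden \cite{Barden}, Wall \cite{Wall1}, Jupp \cite{Jupp}]\label{Low}
Let $M$ be a closed simply connected smooth $n$-manifold with $H_2(M;\Z)$ torsion-free.
\begin{enumerate}[label=\roman*)]
\item If $n=5$, then $M$ is diffeomorphic to $S^5$ or to a connected sum of linear $S^3$-bundles over $S^2$.
\item If $n=6$, then $M$ is determined up to diffeomorphism by the even integer $b_3(M)$ and by the group $H^2(M;\Z)$, together with its cubic form, the class $w_2(M)$ and the linear form given by $p_1(M)$.
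\end{enumerate}
\end{thm}

\section{Appendix: The Paneitz operator}

With the normalisation (\ref{Q}), the Paneitz operator is
\begin{align}\label{Paneitz}
P_gu=\Delta_g^2u+\mathrm{div}_g\Big(\Big(\frac4{n-2}\Ric_g-\frac{n^2-4n+8}{2(n-1)(n-2)}R_g\,g\Big)(\nabla u,\cdot)\Big)+\frac{n-4}2Q_gu .
\end{align}
If $n\geq5$ and $\tilde g=u^{\frac4{n-4}}g$, then $P_{\tilde g}f=u^{-\frac{n+4}{n-4}}P_g(uf)$. In particular, $Q_{\tilde g}$ has the sign of $P_gu$, and the existence of a positive Green function is a conformally invariant property.

\begin{thm}[Gursky--Malchiodi \cite{GM}]\label{GMthm}
Let $(M^n,g)$ be closed and connected, with $n\geq5$, $R_g\geq0$, $Q_g\geq0$ and $Q_g\not\equiv0$. Then $P_g$ is positive definite and its Green function is positive. Moreover, $g$ is conformal to a metric with positive scalar curvature and constant positive $Q$-curvature.
\end{thm}

\end{document}
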